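# Divisors on weak Fano 3-folds and the maximal Picard number

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

We determine the largest Picard number of a weak Fano 3-fold with Gorenstein canonical singularities. It is 190, and it is attained by a smooth 3-fold; the maximum among toric 3-folds is 35. We also describe all the 3-folds for which equality holds.

The main tool is a formula for volume preserving birational maps. It expresses the change of the Picard number as the sum of the coefficients of a divisor on an anticanonical K3 surface. Together with a minimal model program, it reduces the problem to anticanonical degree 2, and there to computations in root systems.

## §0. Outline of the paper:

We work over $\mathbb C$. A *weak Fano 3-fold* is a projective 3-fold $X$ with Gorenstein canonical singularities and $-K_X$ nef and big. These varieties form a bounded family [KMMT], so one can ask for the extreme values of their invariants. For the degree the answer is Prokhorov's bound $-K_X^3\le 72$ [P].

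The corresponding question for the Picard number $\rho(X)$ has been open, also for smooth $X$. A smooth Fano 3-fold has $\rho\le10$ [MM]. Casagrande, Jahnke and Radloff [CJR] raised the problem in the weak Fano case. They proved $\rho\le10$ when no rational curve has anticanonical degree 1, and observed that the toric maximum is 35. H. Liu [Liu] has given explicit bounds for singular 3-folds with $-K$ ample; these do not count crepant divisors. We are not aware of an earlier explicit bound for all weak Fano 3-folds.

**Theorem 0.1.** *Let $X$ be a weak Fano 3-fold.*

*(0.1.1) $\rho(X)\le190$.*

*(0.1.2) Equality holds if and only if $X$ is $\mathbb Q$-factorial and terminal, and its anticanonical model is a hypersurface*
$$y^2=x^3+u^4a_4(u,v)\,x+u^5b_7(u,v)+u^{10}w,\qquad b_7(0,1)\ne0,$$
*in $\mathbb P(1,1,2,4,6)$, with coordinates $u,v,w,x,y$.*

*(0.1.3) There is a smooth weak Fano 3-fold with Picard number 190.*

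In §1 we fix the notation and state the known results which we use.

In §2 we count exceptional divisors of volume preserving maps. For such maps see [CK] and [ACM]; signed counts of exceptional divisors are studied, for other purposes, in [LS] and [LZ].

In §3 we reduce to degree 2. Either $X$ can be blown up to a weak Fano 3-fold of smaller degree, or each divisorial extremal ray in a suitable minimal model program is detected by a $(-1)$-curve on one surface. The program is a version of Mella's $\#$-minimal model program [Me].

§4 contains the examples. It needs only (2.3) and (3.1), and can be read first.

In §5 and §6 we treat degree 2, according to whether $|-K_X|$ is free or not. The Tables in §7 give the numerical data on Du Val points and summarize the bounds.

## §1. Technical background

For a projective 3-fold $W$ with canonical singularities, a *terminalization* is a projective crepant morphism from a $\mathbb Q$-factorial terminal 3-fold. We write $r(W)$ for the Picard number of a terminalization. Thus $r(W)$ is the rank of $\operatorname{Cl}(W)$ plus the number of crepant exceptional divisors. If $V$ is the anticanonical model of a weak Fano 3-fold $X$, then $\rho(X)\le r(V)$, with equality exactly when $X$ is a terminalization of $V$.

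**Definition 1.0.** A *pair* $(W,S)$ consists of a normal projective 3-fold $W$ and a prime Cartier divisor $S$, birational to a K3 surface, such that $(W,S)$ is plt and $\operatorname{div}\Omega=-S$ for a rational 3-form $\Omega$. Two pairs are *equivalent* if a birational map identifies their forms up to a constant.

Then $S$ has Du Val singularities. We denote its minimal resolution by $\tilde S$, and the pull-back of $-K_W$ to $\tilde S$ by $H_W$, or simply $H$. Equivalent pairs have the same $\tilde S$.

Let $\mathcal V$ be the set of divisorial valuations along which $\Omega$ has order 0. A valuation $v$ has discrepancy $\operatorname{ord}_v\Omega$ for $(W,S)$, and $\operatorname{ord}_v\Omega+v(S)$ for $W$. This gives:

**Observation 1.1.** *Let $(W,S)$ be a pair.*

*(1.1.1) $W$ is Gorenstein and canonical. The prime divisors of a terminalization are $S$ and the $v\in\mathcal V$ with $v(S)=0$.*

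*(1.1.2) If $W'$ is a normal projective model on which $-\operatorname{div}\Omega=S'$ is a non-zero effective Cartier divisor, then $(W',S')$ is an equivalent pair.*

**Known results 1.2.** Let $V$ be a Fano 3-fold with Gorenstein canonical singularities, and write $-K_V^3=2g-2$.

(1.2.1) A general $S\in|-K_V|$ is a K3 surface with Du Val singularities [R2], [A]. By inversion of adjunction $(V,S)$ is a pair. By vanishing, the section ring of $H$ is the quotient of the anticanonical ring by the equation of $S$.

(1.2.2) The following is due to Mayer and Saint-Donat [Ma], [SD]. Either $|H|$ is free, or $H\sim gF+\sigma$, with $|F|$ an elliptic pencil and $\sigma$ a section, which is the base locus.

If $g\ge3$ and $|H|$ is free, its ring is generated in degree 1, unless $H\cdot F=2$ for an elliptic curve $F$, or $H\sim2H_1$ with $H_1^2=2$. In the exceptional case with $g=3$, the ample model is a double quadric in $\mathbb P(1,1,1,1,2)$, branched along a quartic section.

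If $g=2$, the ample model is defined in $\mathbb P(1,1,1,2,3)$ by a quadric and a sextic $y^2=x^3+\cdots$. Here $|H|$ is free exactly when $x$ occurs in the quadric; otherwise the quadric has rank 3.

(1.2.3) $-K_V^3\le72$ [P].

(1.2.4) No crepant divisor has a cDV point as its center. If $p\in V$ is not cDV, Reid's ordinary or weighted blow-up of $p$ is crepant [R1, 2.11], [KM, §5.3]. On a terminalization $X$ dominating it,
$$\mathfrak m_p\mathcal O_X=\mathcal O_X(-D)\cdot\mathfrak n,$$
where $D>0$ is Cartier, and $\mathfrak n$ is either $\mathcal O_X$ or the ideal of a smooth point. The point occurs only for the weights $(3,2,1,1)$, where both coordinates of weight 1 vanish on the exceptional divisor.

**Lemma 1.3.** *Let $X$ be a $\mathbb Q$-factorial terminal projective 3-fold with $h^1(\mathcal O_X)=0$. Let $A$ be an effective, big and semiample Cartier divisor, and let $\tilde A_i$ be resolutions of its components. If $e$ is the number of prime divisors on which $A$ is numerically trivial, then*
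$$\rho(X)\le\sum\rho(\tilde A_i)+e.$$
*In particular, $r(V)\le20$ if all the points of $V$ are cDV.*

*Proof.* Let $L$ be numerically trivial on all the $\tilde A_i$, so that $L^2\cdot A=L\cdot A^2=0$. Let $\psi:X\to\bar X$ be the ample model of $A$, and let $Y\in|mA|$ be general, with $m\gg0$. Then $Y$ is smooth and $h^1(\mathcal O_Y)=0$. By the Hodge index theorem a multiple of $L|_Y$ is trivial.

The restriction $\operatorname{Cl}(\bar X)\to\operatorname{Cl}(\psi(Y))$ to a general hyperplane section of a normal 3-fold is injective [RS, Theorem 1]. So $L$ is $\mathbb Q$-linearly equivalent to a $\psi$-exceptional divisor. The components which map to curves have coefficient zero, by negative definiteness on $Y$. This proves the inequality. For the last statement take $A=S$ and use (1.2.4). ∎

For a Weierstrass fibration $y^2=x^3+fx+g$ over a smooth surface, with smooth generic fiber, call a point of the base *bad* if $\operatorname{mult}f\ge4$ and $\operatorname{mult}g\ge6$ there.

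**Observation 1.4.** *The total space is normal, and it is cDV over every point which is not bad.*

Indeed, each fiber contains at most one singular point. Over a general curve through a point which is not bad, we get a minimal Weierstrass surface, which is Du Val.

## §2. Exceptional divisors and the height

**Definition 2.0.** The *height* of a divisor $\sum n_CC$ on $\tilde S$ is $\operatorname{ht}(\sum n_CC)=\sum n_C$.

A pair $(X,S)$ is *good* if $X$ is $\mathbb Q$-factorial and terminal and $S$ is smooth. Then $X$ is smooth along $S$.

For equivalent pairs $X$ and $W$, let $s_X,s_W$ be local equations of the two surfaces at the images of a point of $\tilde S$. The divisors of the functions $(s_W/s_X)|_{\tilde S}$ glue to a divisor
$$N(X/W)\sim H_W-H_X .$$
It is additive under composition, and it vanishes for a terminalization.

The exceptional curves over a Du Val point are the simple roots of a root system. The fundamental cycle is the highest root $\theta$, and $\operatorname{ht}\theta=h-1$, where $h$ is the Coxeter number. We write $\nu$ for the number of positive roots, and $\nu(S)$ for its sum over the singular points of $S$.

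A fiber of an elliptic K3 surface with a section has height $h$, with $h=1$ for an irreducible fiber. Its root system has rank at most 18, so
$$\operatorname{ht}(\text{fiber})\le34. \tag{2.0.1}$$

The next description is standard; compare [ACM].

**Lemma 2.1.** *Let $S$ be a smooth Cartier divisor on a terminal 3-fold $X$. The exceptional valuations of discrepancy 0 for $(X,S)$ are the valuations $v_{C,j}$, where $C\subset S$ is an integral curve and $j\ge1$. Here $v_{C,j}$ is monomial of weights $(j,1)$ in parameters $(s,t)$ at the generic point of $C$, with $S=\{s=0\}$.*

*Proof.* The center lies in $S$, because $X$ is terminal. It is not a point, since all valuations centered at a point have positive discrepancy. So it is a curve $C$. Blow up $C$ near its generic point. If the valuation is not the exceptional divisor, the same argument shows that its center is the copy of $C$ in the strict transform of $S$. This process ends [KM, 2.45], and its $j$-th divisor is $v_{C,j}$. ∎

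**Theorem 2.2.** *For equivalent good pairs,*
$$\rho(X)=\rho(W)+\operatorname{ht}N(X/W).$$

*Proof.* Write $N(X/W)=\sum n_CC$. If $\varphi=s_X^a\varphi_0$ is a rational function, with $\varphi_0$ of order 0 along $S$, then
$$v^X_{C,j}(\varphi)=aj+\operatorname{ord}_C(\varphi_0|_S)\qquad\text{for }j\gg0 .$$
Apply this to generators of the coordinate ring of an affine open set of $W$ meeting $C$, and to generators of the ideal of $C$. We find that for $j\gg0$ the center of $v^X_{C,j}$ on $W$ is contained in $C$. By (2.1) this valuation is some $v^W_{C,i}$, and evaluating on $s_W$ gives $i=j+n_C$.

Outside a finite set $\mathcal C$ of curves, the birational map is an isomorphism at the generic point of $C$. For those curves $n_C=0$ and $v^X_{C,j}=v^W_{C,j}$ for all $j$.

Fix $J\gg0$, and compare the elements of $\mathcal V$ exceptional over $X$ with those exceptional over $W$. Discard from both sets the $v^X_{C,j}$ with $C\notin\mathcal C$ or $j>J$. There remain $J|\mathcal C|$ elements over $X$, and $\sum_{\mathcal C}(J+n_C)$ over $W$. So $\sum n_C$ is the number of divisors of $X$ contracted on $W$, minus the number of divisors of $W$ contracted on $X$. By $\mathbb Q$-factoriality this is $\rho(X)-\rho(W)$. ∎

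**Corollary 2.3.** *If $X$ is good and $(W,S_W)$ is an equivalent pair with $W$ smooth, then*
$$\rho(X)=\rho(W)+\operatorname{ht}N(X/W)-\nu(S_W).$$

*Proof.* Blowing up a singular point of $S_W$ gives an equivalent pair $W'$, with $W'$ smooth and $N(W'/W)=2\theta$. The root system of the point is replaced by $\theta^\perp$, so $\nu$ drops by $2h-3$. On the other hand $\rho$ grows by 1, and $\operatorname{ht}N(X/\cdot)$ drops by $2h-2$. The right-hand side is therefore unchanged. After finitely many steps the surface is smooth, and (2.2) applies. ∎

When $W$ is singular we use an inequality instead.

**Proposition 2.4.** *Let $(V,S_V)$ and $(W,S)$ be equivalent pairs, and let $\varphi\in H^0(V,\mathcal O(S_V))$. Assume that $\operatorname{div}_W\varphi=T-S$, where $T$ is effective and does not contain $S$. Then*
$$r(V)\le r(W)+\operatorname{ht}(T|_{\tilde S}).$$

*Proof.* Let $v_1,\dots,v_k$ be the divisors of a terminalization of $V$ which are not divisors of a terminalization of $W$. Then $r(V)-r(W)\le k$. By (1.1.1), $v_i\in\mathcal V$, $v_i(\varphi)\ge0$, and hence
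$$0<v_i(S)\le v_i(T). \tag{2.4.1}$$

Let $\mathcal W\to\mathbb A^1$ be the deformation of $W$ to the normal bundle of $S$. It is given locally by $s=tz$ in $W\times\mathbb A^1_t\times\mathbb A^1_z$. The fiber $\mathcal W_0$ is the total space of a line bundle over $S$. Put $\mathcal S=\{z=0\}\cong S\times\mathbb A^1$, let $\mathcal T$ be the pull-back of $T$, and set $\Lambda=(1-\epsilon)\mathcal S+\epsilon\mathcal T$.

For small $\epsilon>0$ the restriction of $(\mathcal W,\Lambda)$ to each fiber is klt. So $(\mathcal W,\Lambda+\mathcal W_0)$ is plt [KM, 5.50]. By (2.4.1) the divisors $\mathcal E_i$ defined by $v_i\times\mathbb A^1$ have discrepancy at most 0 for $(\mathcal W,\Lambda)$. By [BCHM, 1.4.3] there is a projective birational morphism $\mu:\mathcal Y\to\mathcal W$, with $\mathcal Y$ $\mathbb Q$-factorial, whose exceptional divisors are exactly the $\mathcal E_i$. The fiber $\mathcal Y_0$ is the strict transform of $\mathcal W_0$, and it is normal by the plt property.

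We claim that the divisors $\mathcal E_i|_{\mathcal Y_0}$ are linearly independent. Suppose that $\sum a_i\mathcal E_i$ restricts to zero. The scheme $\mu^{-1}(\mathcal S)$ is projective over $\mathbb A^1$ and contains the $\mathcal E_i$. Our divisor is numerically trivial on its fiber over 0, hence on its very general fiber. So for very general $t$ it restricts on $\mathcal Y_t$ to an exceptional divisor which is numerically trivial over $W$. The negativity lemma gives $a_i=0$.

Thus the $\mathcal E_i|_{\mathcal Y_0}$ have at least $k$ components in all. Let $P$ be one of them. It is exceptional over $\mathcal W_0$, with center in the zero section $\mathcal S_0$. If $\mathcal S'$ is the strict transform of $\mathcal S$, then $K_{\mathcal Y}+\mathcal S'=\mu^*(K_{\mathcal W}+\mathcal S)$. By adjunction, the discrepancy of $P$ for $(\mathcal W_0,\mathcal S_0)$ is $-\operatorname{ord}_P(\mathcal S'|_{\mathcal Y_0})$.

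The pair $(\mathcal W_0,\mathcal S_0)$ is crepant to the line bundle over $\tilde S$ with its zero section, so it is canonical. Hence $P\not\subset\mathcal S'$, and $P$ is some $v_{C,j}$ of this smooth pair. By (2.4.1) we have $\mu^*\mathcal S\le\mathcal S'+\mu^*\mathcal T$, and therefore
$$j=\operatorname{ord}_P\mathcal S_0\le\operatorname{ord}_P(\mathcal T|_{\mathcal W_0})=\operatorname{ord}_C(T|_{\tilde S}).$$
There are exactly $\operatorname{ht}(T|_{\tilde S})$ such $(C,j)$. ∎

## §3. The reduction to degree 2

**Remark 3.1.** *Let $(X,S)$ be good and let $C$ be an effective divisor on $S$. There is an equivalent good pair $X'$ with $H_{X'}\sim H_X-C$ and $\rho(X')=\rho(X)+\operatorname{ht}C$. It is weak Fano if $H_X-C$ is nef and big. It is smooth if $X$ and all the components of $C$ are smooth.*

Blow up the components of $C$ one at a time, with repetitions, each time inside the strict transform of $S$. The blow-up of an integral curve $\{s=f=0\}$ has at worst the isolated $cA$ points $st=f$. Its exceptional divisor is prime and Cartier, so $\mathbb Q$-factoriality is preserved. The surface $S$ is unchanged. Finally, $S$ is nef and big on $X'$ as soon as its normal bundle is.

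**Strategy.**

($\bullet$) We use (3.1) to lower the degree and raise the Picard number for as long as possible.

($\bullet\bullet$) If this stops in degree at least 4, then $H$ is ample, and we count extremal contractions.

($\bullet\bullet\bullet$) In degree 2 we project from a non-cDV point and apply §2.

Let $X\to V$ be a terminalization, with $g\ge3$ and $S$ general. Then $S$ is smooth on $X$. This is Bertini's theorem away from the base locus. If $H\sim gF+\sigma$, then $H\cdot\sigma>0$, so every $H$-trivial curve is different from $\sigma$ and disjoint from it. Hence $S$ is also smooth along the base locus.

**Lemma 3.2.** *If $g\ge3$, one of the following holds.*

*(3.2.1) There is a weak Fano 3-fold of smaller degree with Picard number larger than $r(V)$.*

*(3.2.2) $H$ is ample on $\tilde S$, and either $-K_V$ is very ample, or $V$ is a double cover $t^2=f$ of a quadric $Q\subset\mathbb P^4$ of rank at least 4.*

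*Proof.* Suppose that $C_0>0$ and that $H-C_0$ lies in the positive cone, with square smaller than $H^2$. Reflect it repeatedly in $(-2)$-curves on which it is negative. Each reflection subtracts an effective divisor, and we end with a nef and big class $H-C$ of the same square. Then (3.1) gives (3.2.1).

We can take for $C_0$ any of the following:

- a $(-2)$-curve orthogonal to $H$;
- an elliptic curve $F$ with $H\cdot F=1$, or with $H\cdot F=2$ if $g\ge4$;
- a member of $|H_1|$, if $H\sim2H_1$.

If none of these exists, (1.2.1) and (1.2.2) give (3.2.2). In the double quadric case the quadric surface is smooth, since otherwise the ample model of $H$ would be singular over its vertex. ∎

**Proposition 3.3.** *In case (3.2.2), $r(V)\le102$.*

*Proof.* By (1.3) we may assume that $V$ has a non-cDV point $p$. Choose $X$ and $D$ as in (1.2.4). The general $S$ is disjoint from $D$.

*The surface $M$.* The anticanonical sections vanishing at $p$ have no other common zero, and they generate a reduction of $\mathfrak m_p$. This is clear if $-K_V$ is very ample. For the double quadric, $f$ must lie in the square of the maximal ideal of $Q$, because otherwise $V$ is smooth at $p$ or has a double point of rank at least 2. So $t$ is integral over the ideal of those sections.

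The ideal $\mathfrak n$ has no proper reduction. Hence these sections give a subsystem of $|-K_X-D|$ whose base scheme is at most one reduced smooth point, and whose image has dimension at least 2. Its general member $M$ is nef, smooth and irreducible. We have $K_M=-D|_M$, and by (1.2.3)
$$K_M^2=-D^3=M^3-S^3\ge-72 .$$

*The program.* The variety $X$ is a Mori dream space [BCHM, 1.3.2], and $K_X+M+S\sim M$ is nef. Run the $(K_X+M)$-minimal model program with scaling of $S$. Since $K_X+M\sim-D$, it ends with a Mori fiber space $X_e\to B$.

Each extremal ray $R$ which occurs satisfies $(K+M_i)\cdot R<0$ and $(K+M_i+t_iS_i)\cdot R=0$, with $0<t_i\le1$. Hence
$$S_i\cdot R>0,\qquad M_i\cdot R=(1-t_i)\,S_i\cdot R\ge0 .$$
So all the rays are $K$-negative, all the $X_i$ are terminal, and neither $M$ nor $S$ is contracted. The pairs $(X_i,M_i)$ are canonical and plt, and $K_{M_i}=(K_{X_i}+M_i)|_{M_i}$. The pairs $(X_i,S_i)$ are plt with $K_{X_i}+S_i\sim0$, so $S_i$ is Du Val with minimal resolution $S$. As $S_e$ maps onto $B$, we have $\rho(X_e)\le21$.

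*Flips are disjoint from $M_i$.* A flipped curve does not lie in $M_{i+1}$. Otherwise its blow-up would have discrepancy at most 0, whereas the flip strictly increases a discrepancy which was at least 0. Since $M_{i+1}$ has degree at most 0 on the flipped curves, it is disjoint from them. So the common image of $M_i$ and $M_{i+1}$ misses the images of the flipping curves.

*Each contracted divisor $E$ meets $M_i$.* Since $S_i\cdot R>0$, the intersection $E\cap S_i$ contains a curve. This is the image of a curve on $S$, which meets the ample curve $M\cap S$. The map $X\dashrightarrow X_i$ is a morphism near $M$, so $E$ meets $M_i$.

*Each divisorial contraction contracts a curve of $M_i$.* If $M_i\cdot R=0$, a contracted curve through a point of $E\cap M_i$ lies in $M_i$. Suppose that $M_i\cdot R>0$. If $E$ were mapped to a curve, its general fiber $\ell$ would lie in the smooth locus, with $-K\cdot\ell=1$ and $M_i\cdot\ell\ge1$. This contradicts $(K+M_i)\cdot\ell<0$. So $E$ is mapped to a point, and the curve $E\cap M_i$ is contracted.

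Now $-K_{M_i}$ is ample over $M_{i+1}$. By induction the $M_i$ are smooth and the contracted curves are disjoint $(-1)$-curves. Thus $K_{M_i}^2$ increases at each divisorial contraction. Since $-K_{M_e}$ is effective, $K_{M_e}^2\le9$. There are at most 81 divisorial contractions, and $\rho(X)\le21+81$. ∎

**Corollary 3.4.** *If $r(V)\le190$ for all $V$ of degree 2, then $r(V)<190$ for all $V$ of higher degree.*

This follows from (3.2) and (3.3) by induction on the degree.

## §4. Examples (The height at work.)

We number the curves over an $E_8$ point as in Table 7.1. If the ambient 3-fold is smooth, the point is resolved by blowing up eight double points, of types $E_8,E_7,D_6,D_4$ and four times $A_1$. The sum of their fundamental cycles is
$$\Theta=(2,6,8,12,14,10,4;\,8).$$
As in (2.3), these blow-ups subtract $2\Theta$ from the normal bundle.

**Example/Theorem 4.1.** *There is a smooth weak Fano 3-fold with $\rho=190$.*

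Let $\tilde P$ be a projective crepant toric resolution of $\mathbb P(1,1,4,6)$. It has one exceptional divisor over the line of $A_1$ singularities, one over the point $\frac14(1,1,2)$, and two over the point $\frac16(1,1,4)$. So $\rho(\tilde P)=5$. Consider the anticanonical surface
$$y^2=x^3+u^5(u^7+v^7).$$
On $\tilde P$ its only singularity is an $E_8$ point. The surface $\tilde S$ is elliptic, with a section $\sigma$ and a fiber $F_0=C_0+\theta$ of type $II^*$. The normal bundle is $6H$, where $H=2F+\sigma$.

Blow up the eight points. We obtain a smooth good pair with $\rho=13$ and normal bundle $6H-2\Theta$. The divisor
$$C=5\sigma+10F_0-2\Theta=5\sigma+10C_0+(16,18,24,26,32,20,12;\,14)$$
is effective, has height 177, and its components are smooth rational curves. Moreover $6H-2\Theta-C\sim H$ is nef, with $H^2=2$. By (3.1) we get a smooth weak Fano 3-fold with $\rho=13+177=190$. $\diamondsuit$

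**Example 4.2.** *There is a smooth weak Fano 3-fold with $|-K_X|$ free and $\rho=117$.*

A general sextic $f_6\in\langle x_1^3x_3^3,\ x_2^5x_3,\ x_1^6,\ x_2^6\rangle$ has a single singular point, of type $E_8$. Take $S=\{y^2=f_6\}$ in the crepant resolution of $\mathbb P(1,1,1,3)$, which has $\rho=2$. The normal bundle is $6H$, with $H$ the class of a line.

The pull-back $G$ of the line $x_1=0$ is a smooth rational curve plus $(2,4,6,8,10,7,4;5)$. So $5G-2\Theta$ is effective of height 107. As above we obtain $H_X=H$ and $\rho=2+8+107$. $\diamondsuit$

## §5. Degree 2, I: *Double solids*

Suppose that $g=2$ and $|H|$ is free. Then $V$ is a double cover of $\mathbb P^3$, and $S=\{y^2=f_6\}$ is a double plane. Put $\nu=\nu(S)$.

On $\tilde S$ write $\operatorname{div}(y)=R+Y$, where $Y$ is exceptional and $R$ is the strict transform of the ramification curve. The curve $R$ is smooth, being part of the fixed locus of the covering involution $\iota$. Let $Z$ be the exceptional $\mathbb Q$-divisor with $Z\cdot C=-1$ for every exceptional curve $C$. It is half the sum of the positive roots. The coefficients $Y_C,Z_C$ are listed in Table 7.1.

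**Lemma 5.1.** *The pull-back $G^*$ to $\tilde S$ of a plane curve $G$ of degree $d$ satisfies*
$$\operatorname{ht}G^*\le d\,(36+\nu/5).$$

*Proof.* We may assume that $G$ is integral. Write $G^*=A_0+A_1$, where $A_1$ is the exceptional part. Then $\operatorname{ht}A_0\le2$ and $\operatorname{ht}A_1=-Z\cdot A_1=Z\cdot A_0$. Let $\kappa$ be the largest ratio $Z_C/Y_C$ among the exceptional curves meeting $A_0$, or 0 if there are none. Since $Y\sim3H-R$,
$$\operatorname{ht}G^*\le2+\kappa\,Y\cdot A_0=2+\kappa\,(6d-R\cdot A_0).$$

If $G$ is not a component of $\{f_6=0\}$, then $R\cdot A_0\ge0$. Table 7.2 gives $30\kappa\le170+\nu$, and the claim follows.

Otherwise $A_0$ is twice a component of $R$, so $R\cdot A_0\ge-4$. Only curves meeting $R$ contribute to $\kappa$. For these Table 7.2 gives $50\kappa\le170+\nu$, which suffices because $6d+4\le10d$. There are two exceptions:

- $G$ contains the cuspidal branch of an $E_7$ point, and $\kappa=49/10$. Then $d\ge3$ and $\nu\ge63$.
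- $G$ has an $E_8$ point, and $\kappa=17/2$. Then $d\ge4$ and $\nu\ge120$.

In both cases $2+\kappa(6d+4)\le d(36+\nu/5)$ directly. ∎

The root system has rank at most 19, so $\nu\le342$. Hence every member of $|H|$ has height at most 104. By (2.0.1) this also holds when $H\sim2F+\sigma$. The next lemma applies to both cases.

**Lemma 5.2.** *Suppose that $V\subset\mathbb P(1,1,1,1,2,3)$ is given by*
$$x_0x_3=A,\qquad y^2=x^3+q_2x^2+q_4x+q_6,$$
*where $A$ and the $q_i$ do not involve $x_0$. Then $r(V)\le127$.*

*Proof.* The second equation defines a 3-fold $W\subset\mathbb P(1,1,1,2,3)$, isomorphic to $V$ where $x_3\ne0$. Away from one smooth point it is an affine Weierstrass fibration over $\mathbb P^2$, so it is normal.

Write $S=\{x_0=\ell\}$, with $\ell$ a general linear form in $x_1,x_2,x_3$. Eliminating $x_0$ shows that $\Omega$ is the Poincaré residue on $W$ divided by $x_3(x_0-\ell)=A-\ell x_3$. By (1.1.2), $W$ is an equivalent pair, and it is Fano.

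If there is no bad point, then $r(W)\le20$ by (1.3) and (1.4). If there is one, the coefficients of the short Weierstrass form are binary forms. Then $W$ is the anticanonical cone over a Du Val del Pezzo surface of degree 1, and $r(W)=10$.

Apply (2.4) to $\varphi=\ell'/(x_0-\ell)$, with $\ell'$ another general linear form in $x_1,x_2,x_3$. Here $T=\{\ell'x_3=0\}$ restricts to two members of $|H|$. One of them is general and has height at most 3. So $r(V)\le20+104+3$. ∎

**Proposition 5.3.** *If $V$ is $y^2=f_4w^2+2f_5w+f_6$, with $f_i\in\mathbb C[x_1,x_2,x_3]$, then $r(V)\le182$.*

*Proof.* After translating $w$, the surface $S=\{w=0\}$ is general, and a terminalization $X$ is good. Put $\Delta=f_5^2-f_4f_6$. It is non-zero, since $V$ is normal and is not the cone over $S$. We will show that
$$\rho(X)\le2+\tfrac12\operatorname{ht}\Delta^*-\nu. \tag{5.3.1}$$
As $\deg\Delta=10$, Lemma 5.1 then gives $\rho(X)\le182$.

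*A good model.* In $\mathbb C(V)(\sqrt{f_6})$ set $z=(f_6+f_5w+y\sqrt{f_6})/w$, and let $\bar z$ be its conjugate. If $\omega$ is the 2-form of $\tilde S$, a direct computation gives
$$z\bar z=\Delta,\qquad \Omega=\pm\,\omega\wedge dz/z .$$

The quotient $B=\tilde S/\iota$ is smooth. Write $\Delta^*=M+\iota M+\tilde\delta$, where $M\ge0$ and $\tilde\delta$ is the reduced sum of the $\iota$-invariant curves of odd multiplicity. No component of $\tilde\delta$ is fixed pointwise.

Work locally on $B$. Let $t$ be an anti-invariant equation of the fixed curve, and put $\beta=t^2$. Let $\mu$ be an equation of $M$, and $\ell$ a non-vanishing linear form. Write $z/(\mu\ell^5)=\xi+\eta t$, with $\xi,\eta\in\mathbb C(V)$. Then $\xi^2-\beta\eta^2=\delta$, where $\delta$ is a local equation on $B$ of the image of $\tilde\delta$. A change of choices multiplies $\xi+\eta t$ by a unit. So the conics
$$\xi^2-\beta\eta^2=\delta\zeta^2$$
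glue to a conic bundle $W\to B$, birational to $V$.

Since $dz/z=t\,d\eta/\xi$ along the fibers, the divisor of $\Omega$ on $W$ is $-\{\zeta=0\}$. This surface is isomorphic to $\tilde S$. The restriction of $W$ to a general curve germ through any point of $B$ has only singularities of types $A$ and $D$. Also $\beta\delta$ is reduced, so $W$ is smooth over all but finitely many points. Thus $W$ has isolated cDV singularities, and a small $\mathbb Q$-factorialization is a good pair.

*The count.* Let $b=b_0+b_1$ be the number of fixed curves of $\iota$, of which $b_1$ are exceptional. Let $o$ be the number of $\iota$-orbits of exceptional curves, so that $\rho(B)=1+o$.

The preimage in $W$ of a branch curve has at most two components. The preimage of any other integral curve is irreducible, because $\beta$ is not a square on the components of $\{\delta=0\}$. Therefore $r(W)\le2+o+b$.

Local equations of the surface are $s_W=\zeta/\eta$ and $s_X=w/\ell$. Along $S$, with $y=\sqrt{f_6}$, we have $wz=2f_6$ and $w\bar z=0$. Hence $(s_W/s_X)|_{\tilde S}=t\mu\ell^6/f_6$, and
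$$\operatorname{ht}N(X/W)=b+\operatorname{ht}M-2(b_0+\operatorname{ht}Y).$$
By (2.2),
$$\rho(X)\le2+\tfrac12\operatorname{ht}\Delta^*+o+2b_1-2\operatorname{ht}Y .$$
Table 7.2 shows that $2\operatorname{ht}Y-o-2b_1=\nu$. This is (5.3.1). ∎

**Corollary 5.4.** *If $g=2$ and $|H|$ is free, then $r(V)\le182$.*

*Proof.* By (1.3) we may assume that there is a non-cDV point. Place its image at $w=1$, $x_1=x_2=x_3=0$. A general plane section of the branch sextic through this point has a non-simple singularity there. So the sextic is $f_3w^3+f_4w^2+f_5w+f_6$.

If $f_3=0$, apply (5.3). Otherwise $f_3$ restricts to a cube on a general plane, and we may take $f_3=x_3^3$. As the section is not of type $E_6,E_7$ or $E_8$, we have $x_3^2\mid f_4$ and $x_3\mid f_5$. Now (5.2) applies, with $x_0=w$ and $A=x$. ∎

## §6. Degree 2, II: *The case of a base point*

Now $H\sim2F+\sigma$. By (1.2.1) and (1.2.2), $V\subset\mathbb P(1,1,1,1,2,3)$ is given by a quadric $Q(x_0,\dots,x_3)$ of rank 4 or 3, and by
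$$y^2=x^3+fx+g .$$

### 6.a The smooth quadric

The base point of $|-K_V|$ is a node. Its complement is an affine Weierstrass fibration over $Q$. If there is no bad point, then $r(V)\le20$.

Otherwise choose coordinates in which a bad point is $(1:0:0:0)$ and $Q$ is $x_0x_3=x_1x_2$. The sections of $\mathcal O_Q(m)$ with multiplicity at least $m$ at this point are the forms in $x_1,x_2,x_3$. So (5.2) gives $r(V)\le127$.

### 6.b The quadric cone: the non-linear case

If $Q$ has rank 3, then $V$ is a hypersurface in $\mathbb P(1,1,2,4,6)$, and $f,g$ have degrees $8,12$ in $u,v,w$. We take the general $S$ to be $\{w=0\}$.

**Proposition 6.1.** *If $f$ or $g$ has degree at least 2 in $w$, then $r(V)\le169$.*

*Proof.* Let $\Sigma_-$ and $\mathfrak f$ be the negative section and a ruling of $\mathbb F_n$. A *model of type $(k,n)$* is a Weierstrass fibration $\pi:W\to\mathbb F_n$ with line bundle $L=\Sigma_-+k\mathfrak f$. Its coefficients are polynomials of degrees $4k,6k$ in $u,v,w$, where $w$ has weight $n$.

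Our equation defines a model of type $(2,2)$. It is an equivalent pair, with $S=\pi^{-1}(\Sigma)$ for a section $\Sigma\sim-K_{\mathbb F_2}-L$ of self-intersection 2.

*Removing the bad points.* A bad point does not lie on $\Sigma$, since $S$ is Du Val. Blow it up, subtract the exceptional curve from $L$, and contract the strict transform of its ruling, as in [MV]. The divisor $K+L$ pulls back to $K+L$ under the blow-up. So we again get an equivalent pair with $S=\pi^{-1}(\Sigma)$, and $\Sigma^2$ grows by 1. If the ruling is $u=0$, there are two cases.

(a) The point lies on $\Sigma_-$. Then $f,g$ are polynomials in $u,v$ and $w'=uw$. The type becomes $(k,n+1)$.

(b) The point does not lie on $\Sigma_-$. After translating $w$, we substitute $w=uw'$ and divide $f,g$ by $u^4,u^6$. The type becomes $(k-1,n-1)$.

Neither move changes the degrees of $f,g$ in $w$. So at each stage $k\le n$ and $2n\le6k$. In type $(0,0)$ there is no bad point: such points would fill a curve, and $W$ would not be canonical.

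After $a$ moves of the first kind and $b$ of the second, the inequality $2n\le6k$ reads $a+2b\le4$. We therefore reach a model $W$ without bad points, with $2\le s:=\Sigma^2\le6$.

*A bound for $r(W)$.* Let $O$ be the zero section, and put $A=O+S$ on a terminalization. Then $A|_O=(s-2)\mathfrak f$ and $A|_{\tilde S}=\sigma+sF$. So $A$ is nef and big, and it is semiample by the base point free theorem. Also $h^1(\mathcal O_W)=0$, since $R^1\pi_*\mathcal O_W=\mathcal O(-L)$.

Let $E\ne O$ be a prime divisor on which $A$ is numerically trivial. It is disjoint from $O$ and $S$. By (1.2.4) and (1.4) its image in $\mathbb F_n$ is a curve. This curve is disjoint from $\Sigma$, so it is $\Sigma_-$. Over a general ruling we have a relatively minimal rational elliptic surface, whose fibers have at most 8 components disjoint from the zero section. So there are at most 8 such $E$, and (1.3) gives
$$r(W)\le20+2+9=31 .$$

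*Comparison with $V$.* Apply (2.4) to $\varphi=q(u,v)/w$, in the original coordinates, with $q$ a general quadratic form. On each base surface the polar divisor of $\varphi$ is $\Sigma$. So $T|_{\tilde S}$ is a sum of $s$ fibers, two of which are general. By (2.0.1), $r(V)\le31+2+4\cdot34=169$. ∎

### 6.c The quadric cone: the linear case

It remains to consider
$$V:\quad\Phi=w\Psi,\qquad\Phi=y^2-x^3-a_8x-b_{12},\qquad\Psi=a_6x+b_{10},$$
where $a_i,b_i$ are binary forms in $u,v$. We have $\Psi\ne0$, since the cone over $S$ is not canonical.

Near the base point, $V$ is $(\mathbb C^2/\pm1)\times\mathbb C_w$. Hence $S$ is smooth on a terminalization $X$, and $X$ is good.

Forgetting $w$ is a birational map to $\mathbb P(1,1,4,6)$, on which $\operatorname{div}\Omega=-\{\Phi=0\}$. On the resolution $\tilde P$ of (4.1), this surface is the Weierstrass model of $\tilde S$. We have $N(X/\tilde P)=\operatorname{div}\Psi\in|5H|$. For a fiber $F$, let $h_F$ be its height and $\nu_F$ its number of positive roots. By (2.3),
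$$r(V)=5+\operatorname{ht}(\operatorname{div}\Psi)-\sum_F\nu_F. \tag{6.2}$$

**Proposition 6.3.** *If $a_6\ne0$, then $r(V)\le184$.*

*Proof.* Let $m_F$ be the multiplicities of the zeros of $\gcd(a_6,b_{10})$, so that $\sum m_F\le6$. Then
$$\operatorname{div}\Psi=3\sigma+\sum m_FF+A .$$
Here $A$ is the pull-back of a horizontal Cartier divisor of the Weierstrass model, and $A\cdot F=2$. Let $A_0$ be the horizontal part of $A$. Let $Z_F$ and $\theta$ be the half sum of the positive roots and the highest root of the fiber $F$. As in (5.1),
$$\operatorname{ht}A\le2+\sum_FZ_F\cdot A_0 .$$

We have $\theta\cdot A_0\le2$ and $2Z_F\le\nu_F\theta$, so $Z_F\cdot A_0\le\nu_F$. If $h_F>29$, the type is $E_8$ or $D_n$ with $n\ge16$. Then $4Z_F\le\nu_F\theta$ by Table 7.1, and $Z_F\cdot A_0-\nu_F\le-60$. As $h_F\le34$ and $m_F\le6$, in all cases
$$m_Fh_F+Z_F\cdot A_0-\nu_F\le29\,m_F .$$
By (6.2), $r(V)\le5+3+2+29\cdot6=184$. ∎

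**Proposition 6.4.** *If $a_6=0$, then $r(V)\le190$. Equality holds exactly for the hypersurfaces in (0.1.2).*

*Proof.* Now $\operatorname{div}\Psi=5\sigma+\sum m_FF$ with $\sum m_F=10$, and (6.2) becomes
$$r(V)=190-\sum_F\bigl(\nu_F-m_F(h_F-18)\bigr).$$
Each summand is non-negative. This is clear if $h_F\le18$, and then it vanishes only when $m_F=\nu_F=0$. Otherwise it is at least $\nu_F-10(h_F-18)$. This number is 161 for $A_{18}$, it is $n^2-21n+200>0$ for $D_n$, and it is 0 for $E_8$.

So equality holds exactly when one fiber has $m_F=10$ and type $II^*$, and all the others are irreducible. In suitable coordinates $b_{10}=u^{10}$, $u^4\mid a_8$, and $b_{12}$ has order exactly 5 at $u=0$. This is the equation in (0.1.2).

Conversely, take such an equation and replace $w$ by $w+q(u,v)$, with $q$ general. By Bertini's theorem $\{\Phi=0\}$ is smooth where $u\ne0$, and its fiber at $u=0$ has type $II^*$. So it defines a pair on $\mathbb P(1,1,4,6)$. The hypersurface $V$ is smooth where $u\ne0$ and at the generic point of $\{u=0\}$, so it is normal. By (1.1) it is a Gorenstein canonical Fano 3-fold, and the computation above gives $r(V)=190$. ∎

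*Proof of Theorem 0.1.* In degree 2, the bound and the case of equality follow from (5.4), §6.a, (6.1), (6.3) and (6.4). By (3.4) the inequality is strict in higher degree. The smooth example is (4.1). ∎

## §7. Tables

$\bullet$ We list first the curves along a chain, and after the semicolon the remaining ones. For $D_n$ the chain has $n-2$ curves, and the two remaining curves meet the last one. For $E_6,E_7,E_8$ the remaining curve meets the third, third and fifth curve of the chain.

$\bullet$ $Y$ is the exceptional part of $\operatorname{div}(y)$ on the resolution of the double plane. It is determined by $Y\cdot C=-R\cdot C$, and $Z$ is determined by $Z\cdot C=-1$.

**Table 7.1.**

| type | $\theta$ | $Y$ | $Z$ |
|---|---|---|---|
| $A_n$ | $1,\dots,1$ | $\min(i,n+1-i)$ | $\frac{i(n+1-i)}2$ |
| $D_n$ | $1,2,\dots,2;\,1,1$ | $i+1;\ \lfloor\frac n2\rfloor,\lfloor\frac n2\rfloor$ | $\frac{i(2n-i-1)}2;\ \frac{n(n-1)}4,\frac{n(n-1)}4$ |
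| $E_6$ | $1,2,3,2,1;\,2$ | $2,4,6,4,2;\,3$ | $8,15,21,15,8;\,11$ |
| $E_7$ | $2,3,4,3,2,1;\,2$ | $3,6,9,7,5,3;\,5$ | $17,33,48,\frac{75}2,26,\frac{27}2;\,\frac{49}2$ |
| $E_8$ | $2,3,4,5,6,4,2;\,3$ | $3,6,9,12,15,10,5;\,8$ | $29,57,84,110,135,91,46;\,68$ |

$\bullet$ In Table 7.2, $o$ is the number of $\iota$-orbits of exceptional curves, and $b_1$ is the number of exceptional curves fixed pointwise. The last two columns are upper bounds for $Z_C/Y_C$, over all exceptional curves and over those meeting $R$.

**Table 7.2.**

| type | $\nu$ | $\operatorname{ht}Y$ | $o$ | $b_1$ | all curves | curves meeting $R$ |
|---|---|---|---|---|---|---|
| $A_n$ | $\frac{n(n+1)}2$ | $\lfloor\frac{(n+1)^2}4\rfloor$ | $\lceil\frac n2\rceil$ | $0$ | $\frac n2$ | $\frac{n+2}4$ |
| $D_n$, $n$ even | $n(n-1)$ | $\frac{n^2+n-2}2$ | $n$ | $\frac{n-2}2$ | $n-\frac73$ | $\frac n2$ |
| $D_n$, $n$ odd | $n(n-1)$ | $\frac{n^2+n-4}2$ | $n-1$ | $\frac{n-3}2$ | $n-\frac73$ | $\frac n2$ |
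| $E_6$ | 36 | 21 | 4 | 1 | $4$ | $\frac72$ |
| $E_7$ | 63 | 38 | 7 | 3 | $\frac{17}3$ | $\frac92$ (smooth branch), $\frac{49}{10}$ (cusp) |
| $E_8$ | 120 | 68 | 8 | 4 | $\frac{29}3$ | $\frac{17}2$ |

$\bullet$ Table 7.3 collects the bounds for $r(V)$. Only the last one is claimed to be sharp.

**Table 7.3.**

| case | bound | reference |
|---|---|---|
| only cDV points | 20 | (1.3) |
| degree at least 4, case (3.2.2) | 102 | (3.3) |
| sextic double solid | 182 | (5.4) |
| degree 2, base point, smooth quadric | 127 | §6.a |
| quadric cone, non-linear in $w$ | 169 | (6.1) |
| quadric cone, linear, $a_6\ne0$ | 184 | (6.3) |
| quadric cone, linear, $a_6=0$ | **190** | (6.4) |
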